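\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1.}\enspace}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\title{\Large\bf The Scalar Curvature Problem on Spheres\\ with a Manifold of Maximum Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\footnotesize\noindent{\bf Abstract.}
We consider the problem of prescribing the scalar curvature $K$ on the standard sphere $S^n$, $n\ge5$. We prove that there are infinitely many solutions when $K$ has a positive local maximum along a closed submanifold of positive dimension, nondegenerate of order $\beta\in[2,n-2)$ in the normal directions. No symmetry is assumed. This proves a conjecture of Wei and Yan in the range of dimensions and orders of their theorem for radial functions. The proof rests on a study of the variational problem at infinity which is uniform in the number of bubbles.}

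\section{Introduction and the Main Results}

Let $g$ be the standard metric of $S^n$ and let $K$ be a function on $S^n$. The Nirenberg problem asks for a metric conformal to $g$ with scalar curvature $K$. Up to a constant factor, such metrics are the $u^{4/(n-2)}g$ for which
$$
(1)\qquad -\Delta_gu+\frac{n(n-2)}4\,u=Ku^{\frac{n+2}{n-2}},\qquad u>0\quad\mbox{on }S^n .
$$
There are obstructions to solving (1), found by Kazdan and Warner \cite{KW}. For existence results based on symmetry, index counting or pinching, see \cite{ES,BC2,BCCH,Li,MM} and the references therein.

This paper is concerned with the existence of infinitely many solutions. Wei and Yan \cite{WY} obtained them for $n\geq5$ when $K$, read on $\R^n$, is radial and has a local maximum of order $\beta\in[2,n-2)$ on a sphere $|x|=r_0$. Their bubbles sit at the vertices of a regular polygon. They conjectured that the symmetry is unnecessary: (1) should have infinitely many solutions when the maximum points of $K$ form a closed manifold of dimension at least one.

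Later constructions weaken the symmetry or produce other configurations \cite{PWW,GMPY}, but keep a rotational invariance. Other infinite families are known for axially symmetric or periodic $K$ \cite{CL,LWX}; see \cite{LNW} for recent work on the axially symmetric case. Without symmetry, arbitrarily large finite numbers of solutions were found for $K$ close to a constant \cite{ABE}. For a related subcritical equation in the plane, the symmetry was removed in \cite{DWY}. To our knowledge, the conjecture has remained open for functions without symmetry.

In order to state the results, we say that $K\in C^1(S^n)$ satisfies condition $({\bf C})$ if it equals a constant $K_0>0$ on a smooth closed connected submanifold $Z$, with $1\le\dim Z\le n-1$, and if in a neighborhood of $Z$
$$
\begin{cases}
K_0-K(x)=(1+o(1))\,Q(x)^{\beta/2}\ \mbox{ as } d(x,Z)\to0,\quad\mbox{with } 2\le\beta<n-2,\\
\nabla K(x)\neq0\ \mbox{ for }x\notin Z.
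\end{cases}
$$
Here $Q\ge0$ is a $C^2$ function which vanishes on $Z$ and whose Hessian is positive definite in the directions normal to $Z$.

\begin{thm}\label{t1}
Let $n\ge5$ and let $K$ satisfy $({\bf C})$. Then Problem $(1)$ has infinitely many solutions. More precisely, it has solutions for which the positive number $\int_{S^n}|K-K_0|\,u^{2n/(n-2)}$ is arbitrarily small.
\end{thm}

\begin{thm}\label{t2}
Let $n\ge5$. Assume that $K\in C^2(S^n)$ has a positive local maximum along a smooth closed submanifold of dimension between $1$ and $n-1$, with negative definite Hessian in the normal directions. Then $K$ is the scalar curvature of infinitely many metrics conformal to $g$.
\end{thm}

Nothing is assumed away from $Z$, where $K$ may have arbitrary critical points and may change sign. The conjecture in \cite{WY} is stated without specifying the order of the maximum. We prove it for the orders allowed in the theorem of \cite{WY}, and make no claim for flatter maxima or for $n\le4$.

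The starting point is the method of Ben Ayed, El Mehdi and Ould Ahmedou \cite{BEO} on the half sphere $S^4_+$, which goes back to \cite{B,BC2,BCCH}. They compare the self interaction of the bubbles with their mutual interaction, build a pseudogradient from this comparison, and conclude by a topological count. In our setting the self interaction wins for very concentrated bubbles, so that $k$ distinct points of $Z$ lie at the bottom of a well. When $k$ is large and the points lie on a curve of bounded length, the mutual interaction takes over at a very small cost in energy. An intersection number modulo $2$ then forces a critical point on the rim of the well. Since the rim is low only for large $k$, the expansions must be uniform in $k$, and this is the main difficulty.

Three further ideas are borrowed. That many bubbles lower the energy is due to Bahri and Coron \cite{BC1}. The cycle of Section 4 is the one used in Gromov's waist theorem \cite{G} and in equipartition problems \cite{KHA}. Adding a Pohozaev direction to the gradient is a device of Jeanjean \cite{J}.

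In Section 2 we reduce the problem to finite dimension and expand the functional and its gradient. Section 3 contains the construction of the pseudogradient. The theorems are proved in Section 4.

\section{General Framework and Expansion of the Functional}

We normalize $K_0=1$ and project stereographically from a point outside $Z$. Then $Z\subset\R^n$, and $K$ is bounded and Lipschitz on $\R^n$. Put $p=\frac{n+2}{n-2}$ and $\nu=\frac{n-2}2$. On $\mathcal D^{1,2}(\R^n)$, with $\la u,v\ra=\int\nabla u\cdot\nabla v$, consider the $C^2$ functional
$$
J(u)=\frac12\|u\|^2-\frac1{p+1}\int Ku_+^{p+1}.
$$
By elliptic regularity and the maximum principle, its nonzero critical points give solutions of (1).

Let $\d(y)=(n(n-2))^{\nu/2}(1+|y|^2)^{-\nu}$, so that $-\Delta\d=\d^p$, and let $A=\int\d^{p+1}$. Fix a small tubular neighborhood $N$ of $Z$, with projection $\pi$, and a small $\mu_0>0$. For
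$$\omega=(a_i,\mu_i)_{i\le k}\in\mathcal X=(N\times(0,\mu_0))^k$$
we set $\d_i=\mu_i^{-\nu}\d((\cdot-a_i)/\mu_i)$ and
$$
\partial_{i,0}=\mu_i\frac{\partial}{\partial\mu_i},\qquad \partial_{i,l}=\mu_i\frac\partial{\partial a_i^l}\ \ (1\le l\le n),\qquad \psi_{i,l}=\partial_{i,l}\d_i .
$$
Gradients $\nabla$ on $\mathcal X$ are taken in the frame $\partial_{i,l}$. We have $|\psi_{i,l}|\le C\d_i$ and $-\Delta\psi_{i,l}=p\d_i^{p-1}\psi_{i,l}$. The self and mutual interactions are
$$
f_i=\frac1{p+1}\int(1-K)\d_i^{p+1},\qquad \e_{ij}=\int\d_i^p\d_j ,
$$
and we write
$$
P=\sum_if_i,\qquad I=\sum_{i<j}\e_{ij},\qquad I_j=\sum_{i\ne j}\e_{ij},\qquad \chi_j=\int|K-K(a_j)|\,\d_j^{p+1}.
$$
\emph{Unless stated otherwise, constants do not depend on $k$, and $o(1)$ tends to $0$ with $P+I$, uniformly in $k$.}

We recall two classical facts. First (see \cite{B}), if $D_{ij}^2=\mu_i^2+\mu_j^2+|a_i-a_j|^2$ and $t_{ij}=\mu_i^2/D_{ij}^2$, then
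\begin{equation}\label{eij}
\e_{ij}\asymp\Big(\frac{\mu_i\mu_j}{D_{ij}^2}\Big)^\nu=\Big(t_{ij}\frac{\mu_j}{\mu_i}\Big)^\nu,\qquad \partial_{i,0}\e_{ij}=\nu\,(1-2t_{ij}+o(1))\,\e_{ij}.
\end{equation}
Secondly (see \cite{R,BE}), the functions $\d_i,\psi_{i,0},\dots,\psi_{i,n}$ are mutually orthogonal, the $\psi_{i,l}$ span the kernel of $-\Delta-p\d_i^{p-1}$, and there is $\Lambda<1/p$ such that
\begin{equation}\label{gap}
\int\d_i^{p-1}\varphi^2\le\Lambda\|\varphi\|^2\qquad\mbox{for }\varphi\perp\d_i,\psi_{i,0},\dots,\psi_{i,n}.
\end{equation}
Scalar products of such functions with different indices $i,j$ are $O(\e_{ij})$. Their Gram matrix is therefore diagonal up to $O(I)$ in operator norm.

\begin{lem}\label{l1}
We have $f_j\asymp\int|1-K|\d_j^{p+1}\asymp(d(a_j,Z)+\mu_j)^\beta$ and $|\nabla f_j|\le C\chi_j\le C\min(\mu_j,f_j)$. Moreover, for each $\kappa>0$,
\begin{equation}\label{df}
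\partial_{j,0}f_j\le(\beta+o(1))f_j,\qquad \partial_{j,0}f_j\le(\kappa+o(1))f_j+C_\kappa\mu_j^\beta .
\end{equation}
\end{lem}
\begin{pf}
Drop the index $j$. Let $z=a-\pi(a)$, let $H$ be the quadratic form $\frac12\nabla^2Q(\pi(a))$, and let
$$\Phi(z,\mu)=\frac1{p+1}\int H(z+\mu y)^{\beta/2}\d(y)^{p+1}dy\asymp(|z|+\mu)^\beta .$$
Since $|1-K|\le Cd(\cdot,Z)^\beta$ on $\R^n$, condition $({\bf C})$ and dominated convergence give $f=\Phi+o(\Phi)$ and $\mu\partial_\mu f=\mu\partial_\mu\Phi+o(\Phi)$ as $|z|+\mu\to0$. For the second relation, let the derivative fall on the bubble.

The function $\Phi$ is homogeneous of degree $\beta$, and it is convex and even in $z$. Hence $\mu\partial_\mu\Phi=\beta\Phi-z\cdot\nabla_z\Phi\le\beta\Phi$. Also $\mu\partial_\mu\Phi=o(\Phi)$ as $\mu/|z|\to0$. This proves \eqref{df}. The bounds involving $\chi_j$ follow from $\int\d_j^p\psi_{j,l}=0$, the Lipschitz property of $K$, and the bound on $|1-K|$.
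\end{pf}

The uniform estimates come from comparing the sum of the bubbles with their maximum. Put
$$\sigma=\sum\d_i,\qquad M=\max\d_i,\qquad\rho=\sigma-M .$$

\begin{lem}\label{l2}
We have $\|\rho\|^2\le2I$ and $\int M^p\rho\le2I$. Furthermore
$$
\|J'(\sigma)\|^2\le C(P+I)^{\frac{n+2}n},\qquad J(\sigma)=\frac{kA}n+P-I+o(P+I).
$$
\end{lem}
\begin{pf}
We have $\|\sigma\|^2=kA+2I$, $\|M\|^2\le kA$ and $\la\sigma,M\ra=\sum\int\d_i^pM\ge kA$. This gives $\|\rho\|^2\le 2I$. The second bound follows from $M^p\rho\le\sum_{i\ne j}\d_i^p\d_j$.

Let $q=(p+1)/p=2n/(n+2)$. Distinguishing $\rho\le M$ and $\rho>M$, we get
$$
\Big|K\sigma^p-\sum\d_i^p\Big|^q\le C\big(|1-K|M^{p+1}+M^p\rho+\rho^{p+1}\big).
$$
The integral of the right side is $O(P+I)$, and Sobolev's inequality gives the estimate of $J'(\sigma)$.

Let $p'=\min(1,p-1)$ and let $\kappa>0$ be small. Distinguishing $\rho\le\kappa M$ and $\rho>\kappa M$, we get
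$$
\Big|\sigma^{p+1}-\sum\d_i^{p+1}-(p+1)\sum_{i\ne j}\d_i^p\d_j\Big|\le C\kappa^{p'}M^p\rho+C_\kappa\rho^{p+1}.
$$
Hence $\int\sigma^{p+1}=kA+2(p+1)I+o(I)$. Finally, by H\"older's inequality,
\begin{align*}
\int|1-K|\Big(\sigma^{p+1}-\sum\d_i^{p+1}\Big)&\le C\int|1-K|(M^p\rho+\rho^{p+1})\\
&\le CP^{1/q}I^{1/2}+CI^{\frac{p+1}2}=o(P+I).
\end{align*}
The expansion of $J(\sigma)$ follows.
\end{pf}

Given a small $\kappa>0$ and $v$ with $\|v\|=o(1)$, we introduce the disjoint sets
$$
\Gamma_i=\{\d_i=M,\ \ \rho+|v|\le\kappa M,\ \ |1-K|\le\kappa\},\qquad\Gamma=\bigcup\Gamma_i .
$$
Lemmas \ref{l1} and \ref{l2} imply that, for fixed $\kappa$,
\begin{equation}\label{bad}
\int_{\Gamma^c}(\sigma+|v|)^{p+1}=o(1),\qquad\max_i\int_{\Gamma_i^c}\d_i^{p+1}=o(1).
\end{equation}
Let $E$ be the orthogonal complement of all the $\psi_{i,l}$.

\begin{lem}\label{l3}
For $P+I$ small, $J''(\sigma)$ is uniformly bounded and its restriction to $E$ has a uniformly bounded inverse. If $\|v\|=o(1)$, then $\|J''(\sigma+v)-J''(\sigma)\|=o(1)$.
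\end{lem}
\begin{pf}
Let $W=\sum\d_i^{p-1}1_{\Gamma_i}$. Since $W\le2(-\Delta\sigma)/\sigma$, we have $\int W\varphi^2\le2\|\varphi\|^2$ for all $\varphi$. Both $K\sigma^{p-1}$ and $K(\sigma+v)_+^{p-1}$ equal $(1+O(\kappa))W$ on $\Gamma$, and are $o(1)$ in $L^{n/2}(\Gamma^c)$. So both second variations are within $O(\kappa)+o(1)$ of the form
$$B(\varphi)=\|\varphi\|^2-p\int W\varphi^2 .$$
It remains to split $E$ into two orthogonal subspaces on which $B$ is uniformly negative and uniformly positive.

Let $\varphi=\sum b_i\d_i$. On $\Gamma_i$ we have $\varphi=b_i\d_i+O(|b|\rho)$, and $\int W\rho^2\le4I$. By \eqref{bad}, $B(\varphi)=(1-p+o(1))\|\varphi\|^2$. The same holds for the projection of $\varphi$ on $E$, which differs from $\varphi$ by $O(I)\|\varphi\|$. These projections form the first subspace.

Now let $\varphi\in E$ be orthogonal to all the $\d_i$. Put $w=W^{1/2}\varphi$, $w_i=w1_{\Gamma_i}$ and $\zeta_i=(-\Delta)^{-1}(W^{1/2}w_i)$. Write $\zeta_i=\zeta_i'+\zeta_i''$, where $\zeta_i'$ is the projection of $\zeta_i$ on the span of $\d_i,\psi_{i,0},\dots,\psi_{i,n}$. Then
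$$
\|w\|_2^2=\Big\la\varphi,\sum\zeta_i''\Big\ra,\qquad\|\zeta_i''\|^2\le\Lambda\|w_i\|_2^2,\qquad|\zeta_i'|\le C\|w_i\|_2\,\d_i ,
$$
where we used \eqref{gap}. We estimate the cross terms. For $x\in\Gamma_i$ and $y\in\Gamma_j$,
$$
2\,|W^{1/2}w|(x)\,|W^{1/2}w|(y)\le w(x)^2\frac{\d_j(y)^p}{\d_i(x)}+w(y)^2\frac{\d_i(x)^p}{\d_j(y)}.
$$
Integrating against the Newtonian kernel, we find
$$\sum_{i\ne j}|\la\zeta_i,\zeta_j\ra|\le\int_\Gamma w^2\frac\rho M\le\kappa\|w\|_2^2 .$$
Moreover
$$
\sum_{i\ne j}|\la\zeta_i',\zeta_j\ra|\le C\|w\|_2\int\rho\,W^{1/2}|w|\le CI^{1/2}\|w\|_2^2,\qquad\sum_{i\ne j}|\la\zeta_i',\zeta_j'\ra|\le CI\|w\|_2^2 .
$$
Thus $\|\sum\zeta_i''\|^2\le(\Lambda+\kappa+o(1))\|w\|_2^2$. It follows that $\int W\varphi^2=\|w\|_2^2\le(\Lambda+\kappa+o(1))\|\varphi\|^2$. Since $p\Lambda<1$, the lemma follows by taking $\kappa$ small.
\end{pf}

\begin{pro}\label{p4}
For $P+I$ small, independently of $k$, there is a unique small $\bar v=\bar v(\omega)\in E$ such that
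\begin{equation}\label{mult}
J'(\sigma+\bar v)=\Psi:=\sum c_{i,l}\psi_{i,l}
\end{equation}
for some numbers $c_{i,l}$. It is of class $C^1$ in $\omega$, and $\|\bar v\|^2+|c|^2=o(P+I)$. The function $F(\omega)=J(\sigma+\bar v)-kA/n$ is invariant under permutations of the bubbles, and
\begin{equation}\label{F}
F=P-I+o(P+I),\qquad|c|\le C|\nabla F| .
\end{equation}
\end{pro}
\begin{pf}
By Lemma \ref{l3}, the projection on $E$ of $J'(\sigma+v)$ is a uniformly bi-Lipschitz function of $v$ in a ball of $E$ of fixed radius. The contraction principle gives $\bar v$, with $\|\bar v\|+|c|\le C\|J'(\sigma)\|$, and the implicit function theorem gives its regularity. The expansion of $F$ then follows from Lemma \ref{l2}. Differentiating the relations $\la\bar v,\psi_{i,l}\ra=0$, we get, for any tangent vector $\xi$,
\begin{equation}\label{dF}
dF(\xi)=\la\Psi,\partial_\xi\sigma\ra-\sum c_{i,l}\la\partial_\xi\psi_{i,l},\bar v\ra .
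\end{equation}
This implies the last inequality.
\end{pf}

In the expansion of the gradient, it is essential that the error for each bubble involves only the interactions of that bubble.

\begin{pro}\label{p5}
For all $j$ and $l$, we have $\partial_{j,l}F=\partial_{j,l}(P-I)+o(I_j+\chi_j)$.
\end{pro}
\begin{pf}
Let $u=\sigma+\bar v$, $\alpha=K(a_j)^{-1/(p-1)}=1+o(1)$ and $\varphi=u-\alpha\d_j$. Let $S_i=p\d_i^{p-1}\sum_lc_{i,l}\psi_{i,l}$ and $|c_i|=\max_l|c_{i,l}|$. Equation \eqref{mult} reads
\begin{equation}\label{lin}
-\Delta\varphi-p\d_j^{p-1}\varphi=\sum_{i\ne j}\d_i^p+\alpha^p(K-K(a_j))\d_j^p+S_j+\mathcal R,
\end{equation}
where
$$
\mathcal R=K\big(u_+^p-(\alpha\d_j)^p\big)-p\d_j^{p-1}\varphi-\sum_{i\ne j}\d_i^p+\sum_{i\ne j}S_i .
$$
The metric $\d_j^{4/(n-2)}dx^2$ is that of a round sphere of fixed radius, with volume element $dm_j=\d_j^{p+1}dx$. Let $\|\cdot\|_*$ be the norm of weak $L^{n/(n-2)}(m_j)$, and put $\tau=\|\varphi/\d_j\|_*$.

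On this sphere, \eqref{lin} is an equation for $\varphi/\d_j$ with a fixed operator whose kernel consists of the first spherical harmonics. Its generalized Green's function is $O(d^{2-n})$, and $\la\varphi,\psi_{j,l}\ra=O(I_j)$. Therefore
\begin{equation}\label{weak}
\tau\le C\Big(I_j+\chi_j+|c_j|+\int|\mathcal R|\d_j\Big).
\end{equation}
In the same way, $\d_j/\d_i$ has norm $O(\e_{ij})$ in weak $L^{n/(n-2)}(m_i)$. Using the sets $\Gamma_i$ associated with $\bar v$, we deduce from \eqref{bad} that
$$
\int_{\Gamma_i^c}\d_i^p\d_j\le C\e_{ij}\,m_i(\Gamma_i^c)^{2/n}=o(\e_{ij})\qquad(i\neq j).
$$
Since $|S_i|=o(1)\d_i^p$, we may thus replace $\mathcal R$, up to an error $o(I_j)$ in $\int|\mathcal R|\d_j$, by
$$
\mathcal R'=K\big(u_+^p-(\alpha\d_j)^p\big)-p\d_j^{p-1}\varphi-\sum_{i\ne j}\d_i^p1_{\Gamma_i}.
$$
From the definition of the $\Gamma_i$,
$$
|\mathcal R'|\le C\begin{cases}\kappa\,\d_j^{p-1}|\varphi|&\mbox{on }\Gamma_j,\\ \kappa^{p'}\d_i^p&\mbox{on }\Gamma_i,\ i\ne j,\\ \d_j^{p-1}|\varphi|+|\varphi|^p&\mbox{on }\Gamma^c.\end{cases}
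$$
The first two regions contribute $O(\kappa\tau+\kappa^{p'}I_j)$. On the third we use \eqref{bad} and the interpolation inequality $\|w\|_p^p\le C\|w\|_*\|w\|_{p+1}^{p-1}$, with $w=1_{\Gamma^c}\varphi/\d_j$:
$$
\int_{\Gamma^c}\big(\d_j^p|\varphi|+|\varphi|^p\d_j\big)\le C\tau\,m_j(\Gamma^c)^{2/n}+C\tau\Big(\int_{\Gamma^c}|\varphi|^{p+1}\Big)^{\frac{p-1}{p+1}}=o(\tau).
$$
As $\kappa$ is arbitrary, \eqref{weak} yields $\int|\mathcal R|\d_j=o(I_j+\chi_j+|c_j|)$.

We now multiply \eqref{lin} by $\psi_{j,l}$ and integrate. The left side vanishes, and we obtain
$$
c_{j,l}\|\psi_{j,l}\|^2=\partial_{j,l}(P-I)+o(I_j+\chi_j+|c_j|).
$$
In particular $|c_j|\le C(I_j+\chi_j)$. By \eqref{dF}, $\partial_{j,l}F=c_{j,l}\|\psi_{j,l}\|^2+O(|c|\,I_j+|c_j|\,\|\bar v\|)$, and the proposition follows.
\end{pf}

\section{Construction of a Pseudogradient Flow}

From now on $k$ is large. We put
$$
\gamma=\frac{n-2}{n-2-\beta},\qquad\lambda=\beta\gamma-1,\qquad\eta=k^{-\lambda}\log k,\qquad\theta=k^{-\lambda}(\log k)^2 .
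$$
Since $\beta\ge2$, we have $\lambda>\gamma>1$. We work in the set $\mathcal V=\{P<3\theta,\ I<9\theta\}$, where $o(1)$ tends to $0$ as $k\to\infty$. The flow must lower $F$ from the level $\eta$ without letting $P$ reach $2\theta$. We first show that, near a critical point, very concentrated bubbles hardly interact.

\begin{lem}\label{l6}
Let $\omega\in\mathcal V$, $0\le\ell\le1$ and $\tau=|\nabla(F+\ell P)(\omega)|$. Then, for every $\mu_*>0$,
$$\sum_{\mu_j\le\mu_*}I_j\le Ck\,(\mu_*+C^k\tau).$$
\end{lem}
\begin{pf}
Write $i\prec j$ if $i\neq j$ and $t_{ji}\ge1/4$. By \eqref{eij}, this implies $\mu_i=o(\mu_j)$. For the other indices $i\ne j$, we have $\partial_{j,0}\e_{ij}\ge\nu\e_{ij}/3$. Proposition \ref{p5} and Lemma \ref{l1} therefore give a constant $C_0\geq1$ such that
$$
I_j\le C_0\sum_{i\prec j}\e_{ij}+C_0(\mu_j+\tau).
$$
If $\mu_j\le\mu_*$, let $n_j$ be the largest length $r\geq0$ of a chain $j\prec j_1\prec\dots\prec j_r$ with all scales at most $\mu_*$, and put $b_j=(2C_0)^{n_j}$. Then $b_i\ge2C_0b_j$ when $i\prec j$. Also $b_j\mu_j\le\mu_*$ and $b_j\le(2C_0)^k$. Multiplying the inequality by $b_j$ and summing over $\mu_j\le\mu_*$, we get
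$$\sum b_jI_j\le\frac12\sum b_iI_i+C_0k\big(\mu_*+(2C_0)^k\tau\big).$$
The lemma follows.
\end{pf}

\begin{pro}\label{p7}
There is $\ell_0>0$ with the following property. For each large $k$ there is $\tau_k>0$ such that $|\nabla(F+\ell P)|\ge\tau_k$ for all $\ell\in[0,\ell_0]$, at all points of $\mathcal V$ where $\theta\le P\le2\theta$ and $0\le F\le\eta$.
\end{pro}
\begin{pf}
At such a point $I=(1+o(1))P$, by \eqref{F}. Since $1/\lambda<1-\beta/(n-2)$, we can fix numbers $b$ and $V$ with
$$0<V<1,\qquad\frac{\beta V}{n-2}<b<V-\frac1\lambda .$$
Put $R=\beta(1+3/\lambda)$. Define $r_j$ by $\mu_j^\beta=\theta^{r_j}$, so that $r_j\ge1-o(1)$, and let
$$w_j=\min(r_j,R)-1+b,\qquad Y_0=\sum w_j\partial_{j,0}.$$
The weights $w_j$ are bounded and at least $b-o(1)$.

Suppose that $|\nabla(F+\ell P)|<\tau_k$, where $\tau_k$ is so small that $kC^k\tau_k=o(\theta)$, with $C\ge1$ the constant of Lemma \ref{l6}. We compute the derivative along $Y_0$.

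\emph{Self interaction.} If $w_j\le V$, we use the first inequality in \eqref{df}. If $w_j>V$, then $r_j>1+V-b$ with $V-b>1/\lambda$, so that $k\mu_j^\beta=o(\theta)$, and we use the second one. This gives
$$dP(Y_0)\le(\beta V+o(1))P.$$

\emph{Mutual interaction.} If $r_j\ge R$, then $\mu_j\le\theta/k^2$. By Lemma \ref{l6}, the pairs containing such an index contribute $o(\theta)$ to $I$ and to $dI(Y_0)$. Consider any other pair, with $\mu_j\le\mu_i$. By \eqref{eij}, $t_{ji}=o(1)$ and
$$d\e_{ij}(Y_0)=\nu\big(w_j+(1-2t_{ij})w_i+o(1)\big)\e_{ij}.$$
If $t_{ij}\le1/\log k$, the coefficient of $\e_{ij}$ is at least $(n-2)b-o(1)$. Otherwise \eqref{eij} gives $(\mu_j/\mu_i)^\nu\le C\theta(\log k)^\nu$, that is, $\nu(r_j-r_i)\ge\beta-o(1)$. The coefficient is then at least $\nu(w_j-w_i)-o(1)\ge\beta-o(1)$. Hence
$$dI(Y_0)\ge(\beta'-o(1))P,\qquad\beta'=\min\{(n-2)b,\beta\}>\beta V .$$

Choose $\ell_0\in(0,1)$ with $(1+\ell_0)\beta V<\beta'$. Proposition \ref{p5} now gives $d(F+\ell P)(Y_0)\le-c\theta$. But this derivative is $O(k\tau_k)=o(\theta)$, a contradiction.
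\end{pf}

Bubbles with $\mu_i\to0$ and $a_i\notin Z$ are not detected by $\nabla F$, so one more direction is needed. By $({\bf C})$ and a partition of unity, there is $X\in C_c^\infty(\R^n,\R^n)$ with $X\cdot\nabla K>0$ on $N\setminus Z$. Let $\xi$ be the vector field on $\mathcal X$ given by $\dot a_i=X(a_i)$, $\dot\mu_i=0$. For $0<h<\eta$, put
$$\mathcal W_h=\{\omega\in\mathcal V:\ P\le2\theta,\ h\le F\le\eta\}.$$
By \eqref{F}, $I\le3\theta$ on $\mathcal W_h$, so this set is closed in $\mathcal X$.

\begin{pro}\label{p8}
Fix a large $k$ and $h\in(0,\eta)$. If $|\nabla F|+|dF(\xi)|$ is not bounded away from $0$ on $\mathcal W_h$, then $(1)$ has a solution with
\begin{equation}\label{small}
\int|1-K|\,u^{p+1}\le C\theta ,
\end{equation}
where $C$ does not depend on $k$.
\end{pro}
\begin{pf}
Take a sequence in $\mathcal W_h$ along which $|\nabla F|+|dF(\xi)|\to0$. In this proof $k$ is fixed, and limits are taken along subsequences. By \eqref{F}, $c\to0$, so the functions $u=\sigma+\bar v$ form a bounded Palais--Smale sequence. They satisfy \eqref{small}, by Lemmas \ref{l1} and \ref{l2} and Proposition \ref{p4}. If some $\mu_i$ does not tend to $0$, then $\d_i$ converges strongly and $\la u,\d_i\ra\ge A/2$. The weak limit of $u$ is then a nonzero critical point satisfying \eqref{small}.

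Assume now that all the $\mu_i$ tend to $0$. Then $I\to0$ by Lemma \ref{l6}. With $\alpha_i=K(a_i)^{-1/(p-1)}$, we have $J'(\sum\alpha_i\d_i)\to0$, and the distance from $\sum(\alpha_i-1)\d_i$ to $E$ tends to $0$. The bi-Lipschitz property in the proof of Proposition \ref{p4} shows that
\begin{equation}\label{prof}
\Big\|u-\sum\alpha_i\d_i\Big\|\to0 .
\end{equation}
We have $\partial_\xi\d_i=-X(a_i)\cdot\nabla\d_i$. This differs from $-X\cdot\nabla\d_i$ by a term bounded in $\mathcal D^{1,2}$, and the same is true for the $\psi_{i,l}$. Integration by parts gives
$$\la X\cdot\nabla\Psi,\bar v\ra+\int(-\Delta\Psi)\,X\cdot\nabla\bar v=O(\|\Psi\|\,\|\bar v\|).$$
So \eqref{dF} becomes $dF(\xi)=-\Pi(u)+O(|c|)$, with a constant depending on $k$, where
\begin{align*}
\Pi(u)&=\int(-\Delta u-Ku_+^p)\,X\cdot\nabla u\\
&=\int\Big(\sum_{r,s}\partial_rX_s\,\partial_ru\,\partial_su-\frac{\mbox{div}X}2|\nabla u|^2+\frac{\mbox{div}(KX)}{p+1}u_+^{p+1}\Big).
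\end{align*}
These integrations by parts are justified by elliptic regularity for \eqref{mult}.

The last expression is uniformly continuous on bounded sets of $\mathcal D^{1,2}$, so we may insert \eqref{prof}. The terms coupling different bubbles tend to $0$. For each bubble, by radial symmetry, the terms containing derivatives of $X$ add up in the limit to
$$A\alpha_i^2\,\mbox{div}X(a_i)\Big(\frac1n-\frac12+\frac1{p+1}\Big)=0 .$$
Hence $\sum\alpha_i^{p+1}X\cdot\nabla K(a_i)\to0$, and every $a_i$ tends to $Z$. Thus $P\to0$ and $F\to0$, contrary to $F\ge h$.
\end{pf}

\begin{pro}\label{p9}
Fix a large $k$ and assume that $(1)$ has no solution satisfying \eqref{small}. For each $h\in(0,\eta)$, there are a flow $\phi_t$ on $\mathcal X$, commuting with permutations, and a time $T$ such that:

(i) $\phi_t$ fixes every point outside $\mathcal V\cap\{F>h/2\}$;

(ii) if $\omega\in\mathcal V$, $P(\omega)\le\eta$ and $F(\omega)\le\eta$, then $\phi_T(\omega)\in\mathcal V$ and $F(\phi_T(\omega))\le h$.
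\end{pro}
\begin{pf}
In this proof, $c_*>0$ denotes a constant depending on $k$ and $h$. At each point of $\mathcal W_h$ we choose a combination $Y$ of the $\partial_{i,l}$ and $\xi$, with coefficients at most $1$ in absolute value, such that $dF(Y)<-c_*$.

Where $P<\theta$, this is possible by Proposition \ref{p8}. Where $P\ge\theta$, Proposition \ref{p7} shows that the segment from $\nabla F$ to $\nabla(F+\ell_0P)$ stays at distance at least $\tau_k$ from $0$. There we take for $Y$ the unit vector opposite to the point of this segment nearest to $0$. It satisfies also $d(F+\ell_0P)(Y)<0$.

These inequalities persist in a neighborhood of the point. We take this neighborhood inside $\mathcal V\cap\{F>h/2\}$, and inside $\{P<\theta\}$ in the first case. A partition of unity, followed by averaging over permutations, gives a smooth field $Y$ supported in $\mathcal V\cap\{F>h/2\}$, with
$$
dF(Y)\le0,\qquad dF(Y)\le-c_*\ \mbox{ on }\mathcal W_h,\qquad d(F+\ell_0P)(Y)\le0\ \mbox{ where }P\ge\theta .
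$$
Its flow is complete, since $|\dot a_i|\le C$, $|\dot\mu_i|\le C\mu_i$, and $P<3\theta$ on its support.

Consider a flow line starting from a point as in (ii). As long as $F\ge h$, the third inequality gives $P\le\theta+\eta/\ell_0<2\theta$, so the flow line lies in $\mathcal W_h$. We conclude with $T=\eta/c_*$.
\end{pf}

\section{Proof of Theorems}

Let $m=\dim Z$. We need one topological ingredient.

\begin{lem}\label{l10}
There are a continuous map $G:Z\to\R^{m-1}$ and a constant $L$ such that the following holds when $k$ is a large power of $2$.

(i) If $a\in Z^k$ and $G(a_1)=\dots=G(a_k)$, then there are at least $k/4$ disjoint pairs $\{i,j\}$ with $|a_i-a_j|\le L/k$.

(ii) There is a closed submanifold $\mathcal C\subset Z^k$ of dimension $(k-1)(m-1)$, invariant under permutations and made of $k$-tuples of distinct points, on which the system $G(a_1)=\dots=G(a_k)$ has exactly one solution up to permutation. This solution is nondegenerate.
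\end{lem}
\begin{pf}
Take a smooth triangulation of $Z$. Let $G$ be affine on each simplex, with values in general position at the vertices. Then $G$ has rank $m-1$ on each $m$-simplex, so every fiber is a union of a bounded number of arcs of bounded length. It can be covered by $k/2$ sets of diameter at most $L/k$. Pairing points within each set leaves at most $k/2$ points unpaired, which proves (i).

Inside one $m$-simplex, choose a chart containing the ball of radius $2$ in $\R^m$, in which $G$ is, up to a constant, the projection along the last axis. Let $\mathcal C_0$ consist of the single configuration $\{0\}$, and let $\mathcal C_{r+1}$ consist of the configurations
$$\Big(e+\frac1{10}B\Big)\cup\Big(-e+\frac1{10}B'\Big),\qquad e\in S^{m-1},\quad B,B'\in\mathcal C_r .$$
All these configurations have their barycenter at $0$ and lie in the ball of radius $10/9$. The two halves are well separated and have barycenters $\pm e$, so $(e,B,B')$ is recovered smoothly, up to exchanging the halves. Hence $\mathcal C_r$ is a closed manifold of dimension $(2^r-1)(m-1)$ of unordered configurations. For $k=2^r$, let $\mathcal C$ be the set of their orderings.

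If $G$ is constant on a configuration, taking barycenters shows that $e$ lies on the last axis and that $G$ is constant on $B$ and on $B'$. By induction there is exactly one such unordered configuration. The same induction shows that the linearized system, which has $(k-1)(m-1)$ equations, has only the zero solution.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t1}]
Let $k$ be a large power of $2$. We claim that (1) has a solution satisfying \eqref{small}. The integral in \eqref{small} is positive for every solution, and $\theta\to0$ as $k\to\infty$, so the claim implies the theorem. Arguing by contradiction, we assume that there is no such solution.

For $a\in Z^k$ and $s>0$, let $\omega(a,s)\in\mathcal X$ be the point with centers $a_i$ and with all the $\mu_i$ equal to $s$. Let $\mathcal Y$ be the set of those $a$ for which $G(a_1)=\dots=G(a_k)$. Put $s_1=L_1k^{-\gamma}$, where $L_1$ is a large constant. For $s\le s_1$, Lemma \ref{l1} gives
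$$P(\omega(a,s))\le Cks_1^\beta=CL_1^\beta k^{-\lambda}\le\eta/2 .$$
Hence $F\le\eta$ at those of these points which lie in $\mathcal V$.

Let $a\in\mathcal Y$ and $s=s_1$. Since $ks_1\to0$, Lemma \ref{l10} and \eqref{eij} give
$$I\ge ck(ks_1)^{n-2}\ge c'L_1^{n-2-\beta}P\ge4P,$$
provided $L_1$ is large enough. Therefore
\begin{equation}\label{end}
\mbox{for }a\in\mathcal Y,\quad\mbox{either }\omega(a,s_1)\notin\mathcal V\ \mbox{ or }\ F(\omega(a,s_1))<0 .
\end{equation}

Next we describe the well. For $h>0$, let
$$\Sigma=\{\omega\in\mathcal X:\ (\pi(a_1),\dots,\pi(a_k))\in\mathcal C,\ P(\omega)=8h\}.$$
With $k$ fixed and $h$ small, the centers of a point of $\Sigma$ stay at a fixed distance from each other, and $\mu_i\le Ch^{1/\beta}$. So $I\le C(k)h^{(n-2)/\beta}$ on $\Sigma$. As $\beta<n-2$, we can fix $h\in(0,\eta)$ so small that
\begin{equation}\label{well}
\Sigma\subset\mathcal V,\qquad F\ge4h\ \mbox{ on }\Sigma,\qquad P(\omega(a,s_1))>8h\ \mbox{ for all }a\in Z^k .
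\end{equation}
We then fix $s_0\in(0,s_1)$ such that $P(\omega(a,s_0))<h/4$ for all $a\in Z^k$.

Let $\phi_t$ and $T$ be given by Proposition \ref{p9}. For $t\in[0,T]$, consider the system
\begin{equation}\label{sys}
a\in\mathcal Y,\qquad\phi_t(\omega(a,s))\in\Sigma,\qquad(a,s)\in Z^k\times[s_0,s_1].
\end{equation}
It has no solution with $s=s_0$ or $s=s_1$. Indeed, the points $\omega(a,s_0)$, and the points $\omega(a,s_1)$ with $a\in\mathcal Y$, are fixed by the flow. They do not belong to $\Sigma$, by the choice of $s_0$, \eqref{end} and \eqref{well}.

System \eqref{sys} says that a continuous equivariant map
$$Z^k\times[s_0,s_1]\longrightarrow\big((\R^{m-1})^k/\mbox{diagonal}\big)\times Z^k\times\R$$
takes a value in the closed submanifold $\{0\}\times\mathcal C\times\{8h\}$. The codimension of this submanifold is $km+1$, the dimension of the source. The permutation group acts freely near $\mathcal C$, and hence near the set of solutions $(t,a,s)$, which is compact. Passing to the quotient, we obtain an intersection number modulo $2$ which does not depend on $t$.

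For $t=0$, the system reads $a\in\mathcal Y\cap\mathcal C$ and $P(\omega(a,s))=8h$. The function $P-8h$ is negative at $s_0$ and positive at $s_1$, so it may be deformed to $s-(s_0+s_1)/2$. By Lemma \ref{l10}(ii), the intersection number is $1$.

Consequently \eqref{sys} has a solution for $t=T$. The point $\omega(a,s)$ lies in $\mathcal V$, since otherwise it would be fixed by the flow and outside $\Sigma$. Proposition \ref{p9}(ii) gives $F(\phi_T(\omega(a,s)))\le h$, which contradicts \eqref{well}. The claim and the theorem are proved.
\end{pf}

\begin{pf}[Proof of Theorem \ref{t2}]
Let $Z$ be a component of the submanifold and let $K_0$ be the value of $K$ on $Z$. Condition $({\bf C})$ holds with $\beta=2<n-2$ and $Q=K_0-K$, because the nondegeneracy of the normal Hessian excludes other critical points near $Z$. Theorem \ref{t1}, applied to $\frac{n-2}{4(n-1)}K$, gives the result.
\end{pf}

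\end{document}
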